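# Pure gravity traveling quasi-periodic water waves of finite steepness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a nonlinear superposition principle for Stokes waves on deep water. On almost every Stokes wave of the global branch, however large, one can place a second Stokes wave of fixed steepness and arbitrarily short wavelength, and obtain an exact, smooth, time quasi-periodic solution. The threshold on the steepness does not depend on the wavelength. The construction can be iterated. It then yields global gravity waves whose surface is $C^1$ and nowhere smoother.

## 1 Introduction

Whether two nonlinear wave trains can coexist forever is a small divisor problem, which KAM theory has solved close to rest. Berti, Franzoi and Maspero constructed quasi-periodic traveling waves with constant vorticity, with surface tension in [BFM1] and without it in [BFM2]. Feola and Giuliani [FG] treated irrotational deep water.

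All these solutions are small in a high Sobolev norm, so a component with wave number $\kappa$ has steepness at most a negative power of $\kappa$. The deep water equations, however, are scale invariant, and steepness is the only measure of the nonlinearity of a wave train. The most familiar two-phase motion, short waves of finite steepness riding on a swell, is out of reach of these results.

The aim of this paper is to construct such motions. Three obstacles arise:

1. The short wave is not small in any norm in which the Cauchy problem is known to be well posed (see [AIT]).
2. A number of Benjamin–Feir unstable sidebands [NS, BMV] proportional to $\kappa$ fits in the period, so one cannot start from a diagonal normal form with real frequencies.
3. The long wave is large.

**The water waves equations.** Consider a two-dimensional, irrotational, infinitely deep fluid under gravity $g$, with spatial period $2\pi$. Let $Z(t,w)$ be the boundary value of the conformal map from the lower half plane onto the fluid. Let $U(t,w)$ be the complex velocity $u-iv$ at $Z(t,w)$. With $D:=\partial_t+b\partial_w$, the equations are (see [Wu] for the first two)
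$$
DZ=\overline U,\qquad D\overline U+ig=iAZ_w,\qquad D\alpha=\rho . \tag{1.1}
$$
The functions $Z-w$ and $U$ are *holomorphic*, meaning that they contain only the modes $e^{ijw}$ with $j\le0$. The mean of $Z-w$ is imaginary and that of $U$ is real. The unknowns $b,A,\alpha$ are real.

The operator $D$ is the material derivative, and the second equation says that the pressure is constant on the surface. The third equation defines a coordinate $\alpha$ in which the surface particles move with constant speed. We fix a Diophantine number $\rho>0$ that is not a quadratic irrational.

**Definition 1.1 (Quasi-periodic traveling wave).** A tuple $\mathbf u=(Z,U,b,A,\alpha)$ as above is *admissible* if:

- $Z-w,\ U,\ b,\ A,\ \alpha-w$ are smooth functions of $(t,w)\in\mathbb T^2$;
- $A$, $\alpha_w$ and $\operatorname{Re}Z_w$ are positive;
- the reflection $(t,w)\mapsto(-t,-w)$ changes $\mathbf u$ into $(-\overline Z,\overline U,b,A,-\alpha)$.

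A *wave* is an admissible solution of (1.1).

In the frame in which the deep fluid is at rest, the surface of a wave is a graph $y=\breve\eta(t,x-\mathsf ct)$ with $\breve\eta\in C^\infty(\mathbb T^2)$. Its particles move quasi-periodically with frequencies $(1,\rho)$. We call $\theta=(t,\alpha)$ the *Lagrangian coordinates* and set
$$
\zeta:=Z_w/\alpha_w=\partial_\alpha Z,\qquad a:=A\alpha_w,\qquad\text{so that}\qquad D^2Z+ig=ia\zeta. \tag{1.2}
$$

**Stokes waves.** For $g=1$, a Stokes wave of speed $c$ is a curve
$$
Y(\vartheta)=\vartheta+i\sum_{n\ge1}Y_ne^{-in\vartheta},\quad Y_n\in\mathbb R,\qquad \frac{c^2}{2|Y'|^2}+\operatorname{Im}Y=\text{const}.
$$
Write $\langle\cdot\rangle$ for averages and let
$$
s(\vartheta):=\int_0^\vartheta\frac{|Y'|^2}{\langle|Y'|^2\rangle},\qquad \Omega:=\frac c{\langle|Y'|^2\rangle}.
$$
Then $(Z,U,b,\alpha)=(Y,\,c/Y',\,c/|Y'|^2,\,s)$ is a steady solution of (1.1) with $\Omega$ in place of $\rho$. After rescaling time it is a wave with $g=\rho^2/\Omega^2$.

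The *global branch* of [BT, Chapters 9–11] is a curve of smooth Stokes waves that starts at rest and approaches the extreme wave. It has a real analytic parametrization near each of its points. "Almost every" refers to these parametrizations.

Near rest we use the steepness $\delta:=Y_1$ as parameter and write $Y_\delta,s_\delta,a_\delta$. The wave action is proportional to
$$
P(\delta):=c\sum_n nY_n^2=\delta^2+O(\delta^3).
$$

Non-degenerate waves are defined in Definition 2.2.

**Theorem 1.2 (KAM for gravity waves of finite steepness).**

1. *Almost every Stokes wave of the global branch is non-degenerate.*

2. *Let $\mathbf u_0$ be a non-degenerate wave with gravity $g_0$. There is $\delta_*>0$ such that the following holds for every $\delta\in(0,\delta_*)$. Define the local steepness $d(t,w)>0$ by*
$$
\sqrt{a_0}\,|\zeta_0|^4P(d)=\text{const},\qquad \max d=\delta. \tag{1.3}
$$
*For every sufficiently large integer $\kappa$ there is a set $\mathcal G_\kappa\subset[g_0-\kappa^{-1/2},g_0+\kappa^{-1/2}]$, whose relative measure tends to $1$ as $\kappa\to\infty$, such that for each $g\in\mathcal G_\kappa$ there is a non-degenerate wave with*
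$$
(Z,U,\alpha)\simeq(Z_0,U_0,\alpha_0),\quad Z_w\simeq\partial_wZ_0\;Y_d'(S),\quad \alpha_w\simeq\partial_w\alpha_0\;s_d'(S),\quad a\simeq a_0\,a_d(S). \tag{1.4}
$$
*Here $\simeq$ is equality up to $O(\kappa^{-1/2})$, uniformly in space and time. The phase $S:\mathbb T^2\to\mathbb T$ satisfies $\nabla S=\kappa\nabla(\alpha_0-\rho t)+O(\kappa^{1/2})$. The short wave may be chosen to run in either direction relative to the fluid.*

Since the new waves are again non-degenerate, the theorem can be iterated.

**Corollary 1.3 (Rough global waves).** *For every modulus of continuity there is a global solution of the water waves equations, periodic in space and, in a moving frame, in time, with the following properties. Its surface is a $C^1$ graph. The velocity and acceleration of the surface particles are continuous, and (1.2) holds with $a>0$. At no time, and on no interval, does its slope admit a multiple of the given modulus.*

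We comment on the result.

1) *Size.* The slope of the short wave stays of order $\delta$ as $\kappa\to\infty$, so the $H^s$ norm of the surface is at least of order $\delta\kappa^{s-1}$. Smallness is required only in a scale invariant norm, and only of the short wave. Corollary 1.3 has no steady counterpart, because steady $C^1$ waves without stagnation are analytic [Le].

2) *Wave action.* Relation (1.3) is the law by which short waves steepen on the crests of long ones [LHS, LH, H+, Wh]. The theorem realizes it for all times by exact solutions.

3) *The parameter.* By scaling, one may fix $g$ and vary the time period instead. No external parameter is used.

4) *What is not proved.* We treat two frequencies, zero vorticity and infinite depth, and we make no claim of stability. The threshold $\delta_*$ depends on the long wave, so the iteration is not shown to produce large slopes.

We comment on the proof.

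5) *Monotonicity instead of Melnikov conditions.* The linearized operator is never diagonalized. We show that its derivative in $g$ has a sign on its approximate kernel (Proposition 4.2), and this gives the measure estimates. Eigenvalue variation is used in KAM theory in [BB], and our inequality resembles Mourre's [Mo].

6) *Bloch spectrum.* The sign comes from a property of small Stokes waves that holds on their whole real Bloch spectrum, including the edges of all instability bands (Proposition 3.3). It is transferred to the modulated wave by a defect measure argument in the spirit of [G].

7) *Regularity.* High norms of the inverse are controlled, with no smallness assumption, by differential operators that almost commute with the linearized one. They are built by the dressing procedure of the KP hierarchy [ZS].

**Further literature.** Time periodic standing waves were constructed in [PT, IPT], quasi-periodic standing waves in [BBHM], and three-dimensional quasi-periodic traveling waves in [FMT]. See [B] for a survey. All these results concern small amplitudes. The expansion of Section 5 is of Whitham–Luke type [Wh, Lu], and the iteration of Section 8 is a variant of that in [BBP].

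## 2 The linearized operator

Let $\mathcal H$ be the Hilbert transform in $w$, so that $|\partial_w|=\mathcal H\partial_w$. Write (1.1) as $F(\mathbf u)=0$, where
$$
F:=(DZ-\overline U,\ D\overline U+ig-iAZ_w,\ D\alpha-\rho).
$$
This is a polynomial of degree two in $\mathbf u$ and $\nabla\mathbf u$. Set $e_3:=(0,0,1)$.

For admissible $\mathbf u$ define
$$
L:=|\partial_w|+(\partial_t+\partial_w\circ b)A^{-1}D,\qquad Q(\varphi):=\langle L\varphi,\varphi\rangle,\qquad \|\varphi\|_E^2:=\|D\varphi\|^2+\|\langle\partial_w\rangle^{1/2}\varphi\|^2 .
$$
In these definitions $b$ is replaced by $(\rho-\alpha_t)/\alpha_w=b-F_3/\alpha_w$. Then $D=\partial_t+\rho\partial_\alpha$ in Lagrangian coordinates, even if $\mathbf u$ is not a solution. In those coordinates $\alpha_w^{-1}L$ becomes $\mathcal L=Da^{-1}D+\mathcal N$, where at each time
$$
\langle\mathcal N\varphi,\varphi\rangle=\frac1{2\pi}\int_{\mathbb T}\int_{\mathbb R}|\varphi(\alpha)-\varphi(\alpha')|^2\frac{w_\alpha(\alpha)w_\alpha(\alpha')}{(w(\alpha)-w(\alpha'))^2}\,d\alpha'd\alpha . \tag{2.1}
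$$
In particular $\mathcal N-|\partial_\alpha|$ has a smooth kernel. "Odd" and "even" refer to the reflection of both variables.

**Lemma 2.1 (Reduction to $L$).** *Let $f=(f_1,f_2,f_3)$ have the symmetry of $F$. There is an odd function $h$ such that every odd $\varphi$ determines a variation $\dot{\mathbf u}$ and a number $\varrho$ with*
$$
dF(\mathbf u)\dot{\mathbf u}=f+\varrho e_3+\mathrm{Err}.
$$
*These objects are obtained from $f,\varphi$ by a fixed number of differentiations, averages, multiplications by functions of $\mathbf u,\nabla\mathbf u$, and applications of $\mathcal H,\partial_w^{-1},\partial_t^{-1},D^{-1}$. Each term of $\mathrm{Err}$ contains $L\varphi-h$, $F(\mathbf u)$, or a derivative of $F(\mathbf u)$.*

*Proof.* Write $\dot Z=\xi Z_w$ and $\dot U=\xi U_w+R$. Let $n:=\operatorname{Im}(\dot Z\overline Z_w)$ and $\operatorname{Re}(RZ_w)=:r=\varphi_w+r_0(t)$. The functions $n$ and $r$ determine the holomorphic functions $\xi$ and $R$, and $\operatorname{Im}(RZ_w)=-|\partial_w|\varphi$.

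Let $\equiv$ denote equality modulo terms containing $F(\mathbf u)$, and put $\dot F=dF\dot{\mathbf u}$. From $DZ_w\equiv\overline U_w-b_wZ_w$ we get
$$
n_t+(bn)_w+\operatorname{Im}(RZ_w)\equiv\operatorname{Im}(\dot F_1\overline Z_w). \tag{2.2}
$$
The function $\Gamma:=\operatorname{Re}(UZ_w)$ satisfies
$$
\Gamma_t+\big(b\Gamma-\tfrac12|U|^2+g\operatorname{Im}Z\big)_w=\operatorname{Re}(F_2\overline Z_w+U\partial_wF_1). \tag{2.3}
$$
Moreover $\dot\Gamma=r+\operatorname{Re}(U\dot Z)_w$, and
$$
D\operatorname{Re}(U\dot Z)+\dot b\,\Gamma-\operatorname{Re}(\overline U\dot U)+g\operatorname{Im}\dot Z\equiv An+\operatorname{Re}(U\dot F_1). \tag{2.4}
$$
Linearizing (2.3) therefore gives
$$
r_t+(br+An)_w\equiv\operatorname{Re}(\dot F_2\overline Z_w-U_w\dot F_1). \tag{2.5}
$$

Let $f_1^*,f_2^*$ be the right sides of (2.2) and (2.5) with $f$ in place of $\dot F$. Both are odd. Define
$$
r_0:=\int_0^t\langle f_2^*\rangle_w,\quad f_4:=\partial_w^{-1}f_2^*-br_0,\quad n:=\frac{f_4-D\varphi}A,\quad h:=(\partial_t+\partial_w\circ b)\frac{f_4}A-f_1^* .
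$$
Then the left side of (2.5) equals $f_2^*$, and that of (2.2) equals $f_1^*+h-L\varphi$. The remaining components of $\dot F_1=f_1$ and $\dot F_2=f_2$ determine $\dot b$ and $\dot A$ algebraically. Finally we solve $D\dot\alpha=f_3-\dot b\alpha_w+\varrho$, where $\varrho$ cancels the mean in $d\theta$. ∎

**Definition 2.2.** A wave is *non-degenerate* if:

- **(N1)** $L$ maps the smooth odd functions onto themselves.
- **(N2)** There are smooth variations with $dF\,\mathbf u_\rho=e_3$ and $dF\,\mathbf u_g=(0,-i,0)$.
- **(N3)** The derivative $\partial_g\mathfrak m$ of $\mathfrak m:=\langle\sqrt a\rangle_\theta$ in the direction $\mathbf u_g$ is not zero.

At such a wave $dF$ is onto in $C^\infty$, by Lemma 2.1. By symmetry, $L$ has no odd kernel in $E$.

Now let $\mathbf u(g)$ be a $C^1$ family and $\chi$ a smooth odd function. Set
$$
M(\varphi):=\langle(\partial_g\mathcal L)\varphi,\varphi\rangle-2\langle\mathcal L\varphi,\chi D\varphi\rangle . \tag{2.6}
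$$
This is the derivative of $Q(\varphi)$ when $\varphi$ is transported by $\mathcal X:=\partial_g|_\theta+\chi D$. In conformal coordinates $\mathcal X=\partial_g+X$ with $X=\chi\partial_t+\chi_1\partial_w$, and
$$
M(\varphi)=-\langle\varphi_w,[X,\mathcal H]\varphi\rangle-\big\langle\mathcal H\varphi,(D\chi)\varphi_w-\chi_wD\varphi\big\rangle+\iint\big(a^{-1}D\chi-\mathcal Xa^{-1}\big)(D\varphi)^2d\theta. \tag{2.7}
$$
Indeed, the last term follows from $[\mathcal X,D]=-(D\chi)D$. The Dirichlet part contributes $-2\iint\tilde\varphi_wX\varphi$, where $\tilde\varphi=\mathcal H\varphi$. Split $2\tilde\varphi_wX\varphi$ into the two terms $\tilde\varphi_wX\varphi\pm\varphi_wX\tilde\varphi$. The first gives the commutator. The second equals $\chi(\tilde\varphi_w\varphi_t-\varphi_w\tilde\varphi_t)$, which we integrate by parts.

## 3 Transversality of the Bloch spectrum

In this section $0<\delta\le\delta_0$, with $\delta_0$ a small absolute constant, and integrals over a period are normalized. Small Stokes waves are analytic in $\delta$, with
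$$
Y=\vartheta+i\delta e^{-i\vartheta}+i\delta^2e^{-2i\vartheta}+O(\delta^3),\qquad c^2=1+\delta^2+O(\delta^3).
$$
By (1.1), $A|Y'|^2=\operatorname{Re}Y'+c^2|Y'|^{-2}(\arg Y')'=1+\delta^2+O(\delta^3)$. Hence, up to $O(\delta^3)$,
$$
s=\vartheta+2\delta\sin\vartheta+2\delta^2\sin2\vartheta,\qquad a_\delta=1,\qquad\Omega^2=1-\delta^2,\qquad B:=\Omega^2/a_\delta=1-\delta^2. \tag{3.1}
$$

Consider functions $e^{i\lambda\Omega t}u$ with $u=\sum_{k\in j+\mathbb Z}u_ke^{iks}$, where $(j,\lambda)\in\mathbb R/\mathbb Z\times\mathbb R$. On them $Q$ becomes the Hermitian form
$$
q(u)=q_{\delta,j,\lambda}(u):=\int\overline u\,|\partial_\vartheta|u\,d\vartheta-\int B\,|(\partial_s+i\lambda)u|^2ds .
$$
Put $p_k=k+\lambda$, $m_k^2=|k|+p_k^2$ and $\|u\|^2=\sum m_k^2|u_k|^2$. Derivatives in $\delta$ are taken with $u$ fixed as a function of $s$.

By (2.1), $q=q_0+\delta q_1+\delta^2q_2+\dots$ is analytic in $\delta$ as a bounded form, uniformly in $(j,\lambda)$. For $0\le j<1$,
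$$
\begin{aligned}
q_0&=\textstyle\sum(|k|-p_k^2)|u_k|^2,\qquad q_1=-4j(1-j)\operatorname{Re}(u_j\overline u_{j-1}),\\
q_2&=\textstyle\sum p_k^2|u_k|^2+2j(1-j)\big(j|u_j|^2+(1-j)|u_{j-1}|^2\big)-2T,\\
T&:=\operatorname{Re}\big(j^2(2-j)u_j\overline u_{j-2}+(1-j)^2(1+j)u_{j+1}\overline u_{j-1}\big).
\end{aligned}\tag{3.2}
$$
To check this, write $e^{iks}=\sum_lc_l(k)e^{il\vartheta}$. By (3.1), $c_{k\pm1}(k)=\pm k\delta$ and $c_{k-2}(k)=(k^2/2-k)\delta^2$, up to $O(\delta^3)$. Since $\sum_llc_l(k)c_l(k')=k\,1_{k=k'}$, the Dirichlet part has entries
$$
k\,1_{k=k'}+2\sum_{l<0}|l|c_l(k)c_l(k').
$$
This gives the entries with $k\ge0$, and the others follow by conjugation.

Horizontal and vertical translations of the wave provide the functions
$$
\varphi_0:=-\delta^{-1}\operatorname{Re}(U-c)=\cos\vartheta+O(\delta),\qquad\varphi_1:=-\Omega\operatorname{Im}U=O(\delta).
$$
They have zero mean in $\vartheta$, $\varphi_0$ is even and $\varphi_1$ is odd. From (1.1),
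$$
B\,\partial_s\varphi_0\,ds=\Omega\delta^{-1}d(\operatorname{Im}Y),\qquad B(1+\partial_s\varphi_1)\,ds=\Omega^2\,d(\operatorname{Re}Y). \tag{3.3}
$$
Together with (2.2), this shows that for periodic $v$
$$
q_{\delta,0,0}(\varphi_0,v)=0,\qquad q_{\delta,0,0}(\varphi_1,v)=\int B\,\partial_s\overline v\,ds. \tag{3.4}
$$

For $e\in\mathbb C^2$ let $e(s):=e_1+e_2\,d\vartheta/ds$, and define
$$
\ell_e(v,\dot v):=e_2\int\mathcal H\varphi_0\,\overline v\,d\vartheta+\int Be(s)\big(\partial_s\varphi_0\,\overline v-\varphi_0\overline{\dot v}\big)ds,\qquad\mathfrak q(e):=-\int B\varphi_0^2|e(s)|^2ds .
$$
For $|j|<1$ and $e=(i\lambda,ij)$, (3.4) gives
$$
q(e^{ij\vartheta}\varphi_0,e^{ij\vartheta}v)=\ell_e\big(v,\partial_sv+e(s)v\big),\qquad q(e^{ij\vartheta}\varphi_0)=\mathfrak q(e). \tag{3.5}
$$

**Lemma 3.1 (Slow modulations).**

1. *The kernel of $q_{\delta,0,0}$ is spanned by $1$ and $\varphi_0$. There is one eigenvalue $2\delta^2+O(\delta^3)$, with real odd eigenfunction $\psi=\sin\vartheta+O(\delta)$. The other eigenvalues are at most $-1$.*
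2. *$\ell_e(\varphi_1,1+\partial_s\varphi_1)$ does not depend on $e_1$.*
3. *If $q_{\delta,0,0}(V,v)+\ell_e(v,\partial_sv)=0$ for all periodic $v$, then $q_{\delta,0,0}(V)-\mathfrak q(e)\gtrsim|e|^2$.*

*Proof.* At $j=\lambda=0$ the kernel of $q_0$ is spanned by $1,\cos s,\sin s$. There $q_1=0$ and $q_2(\sin s)=1$. This proves item 1.

By (3.3), the coefficient of $e_1$ in item 2 is $\Omega^2\delta^{-1}\operatorname{Re}\int(U-c)Y'd\vartheta$. It vanishes because $(U-c)Y'=c(1-Y')$.

For item 3, note that $\ell_e(v,\partial_sv)=-(2e_1+e_2)\int\sin\vartheta\,\overline v+O(\delta|e|\|v\|_{H^1})$. Item 1 then gives $q_{\delta,0,0}(V)\ge|2e_1+e_2|^2-C\delta|e|^2$. Also $\mathfrak q(e)=-\frac12|e_1+e_2|^2+O(\delta|e|^2)$. ∎

**Lemma 3.2 (No pure phase modes).** *There is $\eta>0$, independent of $\delta$, with the following property. If $0<|j|+|\lambda|\le\eta$ and $u\in\ker q$, then $\operatorname{dist}(u,\mathbb Ce^{ij\vartheta}\varphi_0)\gtrsim\eta\|u\|$.*

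*Proof.* We omit the factor $e^{ij\vartheta}$. Put $\xi=|j|+|\lambda|$, $m^2=|j|+\lambda^2$ and $\psi_0=1+i\lambda\varphi_1$. Suppose that a kernel vector has the form
$$
u=\varphi_0+z\psi+z_0\psi_0+V,\qquad|z|+m|z_0|+\|V\|\le\eta,
$$
with $V$ in the negative spectral subspace of $q_{\delta,0,0}$.

Apart from the term $|j||z_0|^2$, the form is analytic in $(\delta,j,\lambda)$. It is explicit at $\delta=0$ and at $\xi=0$. With (3.4), (3.5), parity and Lemma 3.1, this gives
$$
\begin{gathered}
q(\varphi_0)=-\tfrac12(\lambda+j)^2+O(\delta\xi^2),\qquad|q(\varphi_0,\psi)|=\tfrac12|2\lambda+j|+O(\delta\xi),\\
q(\psi)=\delta^2+O(\delta^3+\xi^2),\qquad q(\psi_0)=|j|-\lambda^2+O((\delta+\xi)m^2),\\
q(\varphi_0,\psi_0)=O(\xi m^2),\qquad q(\psi,\psi_0)=O(\delta m^2),\\
|q(\varphi_0,V)|+|q(\psi,V)|\lesssim\delta\xi\|V\|,\qquad|q(\psi_0,V)|\lesssim\delta m^2\|V\|,\qquad-q(V)\gtrsim\|V\|^2 .
\end{gathered}
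$$
Let $x=m^2|z_0|\le\eta m$. Testing the equation with $V$ gives $\|V\|\lesssim\delta(\xi+x)$. Next we test with $\varphi_0-z\psi$ and take real parts, and we test with $\psi$. This gives
$$
(\lambda+j)^2+\delta^2|z|^2\lesssim(\delta+\eta^2)\xi^2+\xi x+x^2,\qquad|2\lambda+j|\lesssim\delta\xi+(\delta^2+\xi^2)|z|+\delta x .
$$
Hence $\xi+\delta|z|\lesssim x$.

If $|j|\le4\lambda^2$, then $m\lesssim\xi$, so $\xi\lesssim\eta\xi$. If $|j|>4\lambda^2$, testing with $\psi_0$ gives $x\lesssim m^2x$. For small $\eta$, both cases force $\xi=0$, which is excluded. ∎

**Proposition 3.3 (Transversality).** *If $(j,\lambda)\neq(0,0)$ and $0\ne u\in\ker q$, then $\partial_\delta q(u)>0$.*

*Proof.* Let $\|u\|=1$. The equation gives
$$
\sum m_k^{-2}(|k|-p_k^2)^2|u_k|^2=O(\delta^2). \tag{3.6}
$$
We first eliminate $q_1$. With $p=p_j$ and $t'=(p+j)/2$, we have the identity
$$
j(1-j)=(1-t')(j-p^2)+t'\big(1-j-(p-1)^2\big).
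$$
Let $|p|\le3$. Then $|t'|\lesssim m_j$ and $|1-t'|\lesssim m_{j-1}$. Rows $j$ and $j-1$ of the equation read
$$
\begin{aligned}
(j-p^2)u_j&=2\delta j(1-j)u_{j-1}+O(\delta^2m_j),\\
\big(1-j-(p-1)^2\big)u_{j-1}&=2\delta j(1-j)u_j+O(\delta^2m_{j-1}).
\end{aligned}
$$
They yield
$$
\frac{q_1}{2\delta}=-4j(1-j)\big(t'|u_j|^2+(1-t')|u_{j-1}|^2\big)+O(\delta).
$$
For $|p|>3$ both sides are $O(\delta)$, by (3.6). Thus (3.2) gives
$$
\frac{\partial_\delta q(u)}{2\delta}=\sum\big(p_k^2-2p_kk(1-|k|)_+\big)|u_k|^2-2T+O(\delta). \tag{3.7}
$$
Since $2\sqrt x(1-x)\le4/\sqrt{27}<0.8$ on $[0,1]$, each coefficient is at least $0.6\,p_k^2-0.4|k|$. By (3.6) the sum is at least $0.1-O(\delta)$.

Suppose that $\partial_\delta q(u)\le0$ along a sequence $\delta\to0$. Then $T$ does not tend to zero. By conjugation we may assume that its first term does not. Along a subsequence $j$ stays away from $0$, and (3.6) forces $p^2-j\to0$ and $(p-2)^2-(2-j)\to0$. Hence $(j,p)\to(1,1)$, that is, $(j,\lambda)\to(0,0)$ in $\mathbb R/\mathbb Z\times\mathbb R$.

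Take the representative $j\to0$. By (3.6), the modes other than $j$ and $j\pm1$ tend to zero, and (3.7) equals
$$
|u_{j+1}-u_{j-1}|^2+\tfrac12m_j^2|u_j|^2+o(1).
$$
So $u$ approaches $\mathbb Ce^{ij\vartheta}\varphi_0$, which contradicts Lemma 3.2. ∎

## 4 Proof of Theorem 1.2 and Corollary 1.3

Item 1 of the theorem is proved in Appendix A. For item 2 set $\varepsilon=\kappa^{-1/2}$ and $I=[g_0-\varepsilon,g_0+\varepsilon]$.

A family of functions depending on $\varepsilon$ and $g\in I$ is *moderate* if its $C^s$ norms, and those of its $g$-derivative, are $O(\varepsilon^{-C(s+1)})$ with $C$ independent of $s$. It is *negligible* if these norms are $O(\varepsilon^N)$ for all $s$ and $N$. Admissible tuples are *uniformly admissible* if
$$
Z-w,\quad\alpha-w,\quad\nabla Z,\quad\nabla\alpha,\quad U,\quad b,\quad A^{\pm1},\quad\alpha_w^{-1},\quad(\operatorname{Re}Z_w)^{-1}
$$
are uniformly bounded.

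In the next two propositions $\delta<\delta_*(\mathbf u_0)$ is fixed.

**Proposition 4.1 (Approximate solutions).** *There are moderate families $\mathbf u^\varepsilon(g)$ and $\mathbf v^\varepsilon(g)$ such that $F(\mathbf u^\varepsilon)$ and $dF(\mathbf u^\varepsilon)\mathbf v^\varepsilon-e_3$ are negligible. The family $\mathbf u^\varepsilon$ is uniformly admissible and satisfies (1.4). Along it, $\partial_g\mathfrak m$ stays away from zero.*

**Proposition 4.2 (Monotonicity).** *There are a moderate $\chi$ and a sign $\pm$ such that, for small $\varepsilon$, all $g\in I$ and all real odd $u$,*
$$
\varepsilon^{20}\|u\|_E^2\le\pm M(u)+\varepsilon^{-20}\|Lu\|_{E^*}^2 . \tag{4.1}
$$

**Theorem 4.3 (Nash–Moser).** *Assume the conclusions of Propositions 4.1 and 4.2, and fix $N$. For small $\varepsilon$ there are a family $\mathbf u\in C^1(I;C^\infty)$, at distance at most $\varepsilon^N$ from $\mathbf u^\varepsilon$ in $C^1(I;C^{10})$, and a set $\mathcal G\subset I$ with $|\mathcal G|\ge(1-\varepsilon)|I|$. For $g\in\mathcal G$, $\mathbf u(g)$ is a wave that satisfies (N1), and (N2) with $\mathbf u_g=\partial_g\mathbf u$.*

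For large $N$, (1.4) and (N3) pass from $\mathbf u^\varepsilon$ to $\mathbf u$. This proves item 2 of Theorem 1.2.

*Proof of Corollary 1.3.* Start from a non-degenerate Stokes wave and apply the theorem repeatedly, with parameters $\delta_n,\kappa_n$.

By (1.4), step $n$ changes $\zeta$ and $a$, as functions of $\theta$, by $O(\delta_n)$ in the uniform norm. It changes $Z,U,\alpha,g$ by arbitrarily little. It creates an oscillation of $\arg\zeta$ of size at least $\min d_n$ on every interval of length $C_n/\kappa_n$, at every time. Here $d_n$ and $C_n$ do not depend on $\kappa_n$.

Choose $\kappa_n$ so that the given modulus at $C_n/\kappa_n$ is less than $n^{-1}\min d_n$. Choose the later $\delta_{n'}$ so small that their total effect is less than $\frac14\min d_n$, and that $a$ and $\operatorname{Re}\zeta$ stay bounded below. Then $Z$, $U$, $\alpha$, $\zeta$, $a$ and $D^2Z$ converge uniformly, and the limit has the stated properties. ∎

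## 5 Approximate solutions

We prove Proposition 4.1. Fix the direction $\varsigma=\pm1$.

The slow unknowns are a tuple $\mathbf u^\flat$, an even function $d>0$, and an odd function $\sigma$ such that $\sigma-\omega t$ is periodic. Put
$$
S=\varepsilon^{-2}(\alpha^\flat-\rho t)+\varepsilon^{-1}\sigma,\quad k=\varepsilon^2S_w,\quad\zeta=Z^\flat_w/k,\quad a^\flat=kA^\flat,\quad\varpi=\varsigma\sqrt{a^\flat}\,c(d),
$$
and $D^\flat=\partial_t+b^\flat\partial_w$. We look for
$$
Z=Z^\flat+\varepsilon^2W,\quad U=U^\flat+\varepsilon V,\quad b=b^\flat+\varepsilon\frac{\beta-\varpi}k,\quad A=\frac{\tilde a}k,\quad\alpha=\alpha^\flat+\varepsilon^2\gamma .
$$
The fast unknowns $W,V,\beta,\tilde a,\gamma$ are functions of $(t,w,\vartheta)$, evaluated at $\vartheta=S$. The functions $W$ and $V$ contain only negative modes in $\vartheta$. In this section primes and brackets refer to $\vartheta$, and $y':=\zeta+W'$.

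If $\varepsilon D^\flat S=\varpi$, then $F(\mathbf u)=F(\mathbf u^\flat)+(\varepsilon G_1,G_2,\varepsilon G_3)$, where
$$
\begin{aligned}
G_1&=\beta y'-\varpi\zeta-\overline V+\varepsilon D^\flat W+O(\varepsilon^2),\\
G_2&=\beta\overline V'+ia^\flat\zeta-i\tilde ay'+\varepsilon\big(D^\flat\overline V+(\beta-\varpi)\overline U^\flat_w/k\big)+O(\varepsilon^2),\\
G_3&=\beta(1+\gamma')-\varpi+O(\varepsilon).
\end{aligned}
$$

**The fast equations.** For arbitrary slow unknowns, we solve
$$
G_1=i\mu_1\zeta,\qquad G_2=\mu_2\zeta+\mu_4\,N\,y'/|y'|^2,\qquad G_3=\mu_3,\qquad N:=\operatorname{Im}(W\overline\zeta), \tag{5.1}
$$
in formal powers of $\varepsilon$. The real counterterms $\mu_i$ do not depend on $\vartheta$.

At $\varepsilon=0$ a solution is the rescaled Stokes wave of steepness $d$:
$$
W=\zeta(Y_d-\vartheta),\quad V=\varpi\overline\zeta\Big(\frac1{Y_d'}-1\Big),\quad\beta=\frac\varpi{|Y_d'|^2},\quad\tilde a=\frac{a^\flat a_d}{s_d'},\quad\gamma=s_d-\vartheta .
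$$
It has $\mu_1=\mu_2=\mu_4=0$ and $\varpi+\mu_3=\varsigma\sqrt{a^\flat}\,\Omega(d)$.

The linearization of $(G_1,G_2)$ in the fast unknowns is the steady case of (2.2) and (2.5), with
$$
f_1^*=\operatorname{Im}(f_1\overline{y'}),\qquad f_2^*=\operatorname{Re}(f_2\overline{y'}-V'f_1).
$$
By Lemma 3.1(1) and the proof of Lemma 2.1, it is solvable exactly when
$$
\langle f_1^*\rangle=0,\qquad\langle f_2^*\rangle=0,\qquad\langle\operatorname{Re}(\zeta V)f_1^*+Nf_2^*\rangle=0 . \tag{5.2}
$$
On the counterterms $\mu_1,\mu_2,\mu_4$, these functionals form a triangular matrix with diagonal $|\zeta|^2,|\zeta|^2,\langle N^2\rangle$. The equation for $G_3$ determines $\gamma$ and $\mu_3$. Thus (5.1) is solvable to all orders. The coefficients are smooth functions of the jets of the slow unknowns, and the construction commutes with the reflection.

We compute $\mu_4$ at order $\varepsilon$. Denote $D^\flat$ by a dot, and note that $\overline U_w^\flat/k\equiv\dot\zeta$ modulo $F(\mathbf u^\flat)$. The terms of order $\varepsilon$ in $G_1,G_2$ give
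$$
f_1^*=\operatorname{Im}(\dot W\overline{y'}),\qquad f_2^*=\operatorname{Re}\big(\dot Vy'+(\beta-\varpi)\dot\zeta\,\overline{y'}-V'\dot W\big).
$$
At leading order, $(\beta-\varpi)\overline{y'}=V-\varpi\overline{W'}$ and $Vy'=-\varpi\overline\zeta W'$. Hence $\langle f_2^*\rangle=0$, and $\mu_2=O(\varepsilon^2)$. The third functional in (5.2) vanishes on the counterterm $\mu_1$, since $\langle VW'\rangle=0$.

Consider
$$
\mathcal P:=\langle N\operatorname{Re}(Vy')\rangle=-\tfrac\varsigma2\sqrt{a^\flat}\,|\zeta|^4P(d).
$$
Differentiate it, integrate the term containing $\dot W'$ by parts, and use
$$
\operatorname{Im}(\dot W\overline\zeta)\,y'-\operatorname{Im}(y'\overline\zeta)\,\dot W=\operatorname{Im}(\dot W\overline{y'})\,\zeta .
$$
The result is
$$
\dot{\mathcal P}-\langle\operatorname{Re}(\zeta V)f_1^*+Nf_2^*\rangle=\varpi\Big\langle\operatorname{Im}(W\overline\zeta)\operatorname{Re}(W'\overline{\dot\zeta})-\operatorname{Im}(W\overline{\dot\zeta})\operatorname{Re}(W'\overline\zeta)\Big\rangle=0 .
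$$
The right side vanishes because both averages equal $\frac12\operatorname{Re}(\zeta\overline{\dot\zeta})\operatorname{Im}\langle W\overline{W'}\rangle$. Therefore $\langle N^2\rangle\mu_4\equiv\varepsilon D^\flat\mathcal P+O(\varepsilon^2)$.

**The slow equations.** It remains to solve
$$
F(\mathbf u^\flat)+(i\varepsilon\mu_1\zeta,\ \mu_2\zeta,\ \varepsilon\mu_3)=0,\qquad\varepsilon^{-1}\mu_4=0,\qquad D^\flat\sigma=\varpi+\mu_3 . \tag{5.3}
$$
These equations imply $\varepsilon D^\flat S=\varpi$. At $\varepsilon=0$ they are equivalent to
$$
F(\mathbf u^\flat)=0,\qquad D^\flat\mathcal P=0,\qquad D^\flat\sigma=\varsigma\sqrt{a^\flat}\,\Omega(d). \tag{5.4}
$$
They are solved by $\mathbf u_0$ and the function $d$ of (1.3), with $\omega=\omega_0:=\varsigma\langle\sqrt{a_0}\,\Omega(d)\rangle_\theta$.

The linearization of (5.4) is triangular and onto in $C^\infty$:

- $dF(\mathbf u_0)$ is onto.
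- The second equation has an odd right side, so it determines the variation of $\mathcal P$ up to a constant.
- Since $\Omega'<0<P'$, this constant adjusts the mean in the third equation.

Hence (5.3) has a solution in formal powers of $\varepsilon$, $g-g_0$, $\omega-\omega_0$ and a variation of $\rho$. We sum all the series by Borel's lemma. We choose $\omega\in\varepsilon(\mathbb Z+\kappa\rho)$ with $|\omega-\omega_0|\le\varepsilon$, so that $e^{iS}$ is periodic. By non-stationary phase, $Z-w$ and $U$ are holomorphic and normalized up to negligible terms, which we remove.

This defines $\mathbf u^\varepsilon$. Its derivative in $\rho$, with $\omega/\varepsilon-\kappa\rho$ fixed, is $\mathbf v^\varepsilon$. Formula (1.4) holds by construction, and $\operatorname{Re}Z_w$ is bounded below if $\delta$ is small.

**Dependence on $g$.** At $\varepsilon=0$, differentiate (5.4) in $g$, with $\omega$ and $\theta$ fixed. Let $C_*$ be the logarithmic derivative of the constant $\mathcal P$. Uniformly for small $\delta$,
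$$
\frac{P'(d)}{P(d)}\,\partial_gd=C_*+O(1),\qquad\tfrac12C_*\big\langle\sqrt{a_0}\,d^2\big\rangle_\theta\,(1+O(\delta))=\partial_g\mathfrak m(\mathbf u_0)+O(\delta^2). \tag{5.5}
$$
By (N3), $\partial_gd$ has a fixed sign and size $\delta^{-1}$. The last equation of (5.4) shows that $\partial_g\sigma$ is bounded independently of $\delta$. Since $a_d=1+O(d^3)$, we have
$$
\partial_g\mathfrak m(\mathbf u^\varepsilon)=\partial_g\mathfrak m(\mathbf u_0)+O(\delta)+o(1)\qquad\text{as }\varepsilon\to0 .
$$
This completes the proof of Proposition 4.1.

**The phase mode.** The $\vartheta$-derivative of the formal solution solves the linearized equations. Let $\Psi$ have zero mean in $\vartheta$ and total derivative $\partial_w\Psi=\Gamma-\langle\Gamma\rangle$. Set
$$
\varphi_*:=\varepsilon^{-2}\big(\Psi'-\operatorname{Re}(UZ')\big),\qquad n_*:=\varepsilon^{-2}\operatorname{Im}(Z'\overline Z_w).
$$
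By (2.3), the function $\Psi_t+b\Gamma-\frac12|U|^2+g\operatorname{Im}Z$ does not depend on $\vartheta$. Differentiating it in $\vartheta$, and using (2.4) and (2.2), we find, up to negligible terms,
$$
D\varphi_*=-An_*,\qquad L\varphi_*=0,\qquad\langle\varphi_*\rangle=0,\qquad\langle n_*\rangle=O(\varepsilon^2). \tag{5.6}
$$
Moreover $\varphi_*=\varepsilon\operatorname{Re}(\zeta V)+O(\varepsilon^2)$. This is $\varepsilon\varphi_0$ times a nonvanishing slow factor, up to $O(\varepsilon^2)$.

## 6 The linearized operator at a modulated Stokes wave

We prove Proposition 4.2. We use the slow coordinates $(t,\alpha^\flat)$, with $\partial:=\partial/\partial\alpha^\flat$ and $D_0:=\partial_t+\rho\partial$. A *two-scale function* is a smooth function of $(t,\alpha^\flat,\vartheta,g,\varepsilon)$ evaluated at $\vartheta=S$.

We have $D=D_0+\varepsilon\beta_1\partial$, where $\beta_1$ is two-scale and even in $\vartheta$ at leading order. Let $\nu:=D_0\sigma$, which does not vanish. By (5.4), $a^{-1}=B/\nu^2+O(\varepsilon)$.

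Multiplication by $\varepsilon$ times a two-scale function is uniformly bounded on $L^2_tH^{1/2}$ and on its dual. Hence sequences that are bounded in $E$ are precompact in $L^2$.

### 6.1 The choice of $\chi$

Let $\chi:=-\partial_g\sigma/\nu$. Then $\mathcal X^\flat:=\partial_g+\chi D_0$ annihilates $S$. By (5.5), $\dot d:=\mathcal X^\flat d$ has a fixed sign if $\delta_*$ is small. We assume $\dot d>0$. In the other case $M$ is replaced by $-M$.

Since $\mathcal X(\alpha-\rho t)=0$, we have
$$
\mathcal X=\mathcal X^\flat+\varepsilon^2\beta_2\partial_w,\qquad\beta_2=-\dot d\,\partial_\delta s/\alpha_w+O(\varepsilon).
$$
Also $\mathcal X^\flat\nu=-(D_0\chi)\nu$. Formula (2.7) shows that $|M(v)|\lesssim\|v\|_E^2$.

Suppose that $v$ is bounded in $E$ and tends to zero in $L^2$. Commutators of $\mathcal H$ with slow functions are smoothing, so (2.7) becomes
$$
M(v)=Q\big(v,(D_0\chi)v\big)-\langle v_w,[\varepsilon^2\beta_2,\mathcal H]v_w\rangle-\iint\dot d\,\nu^{-2}\,\partial_\delta B\,(Dv)^2d\theta+o(1). \tag{6.1}
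$$
The same computation for the Stokes family, with $\chi=0$, gives
$$
\partial_\delta q(u)=\big\langle u_\vartheta,[\partial_\delta s/s',\mathcal H]u_\vartheta\big\rangle-\int\partial_\delta B\,|(\partial_s+i\lambda)u|^2ds. \tag{6.2}
$$

### 6.2 Phase modulations

The form $M$ degenerates on slow modulations of $\varphi_*$, so we measure them in a weaker norm. Call $f$ *low* if its frequencies in $\alpha^\flat$ are at most $\kappa/10$. Put
$$
\nabla_\varepsilon f:=(\varepsilon D_0f,\ \varepsilon^2\partial f),\qquad\|u\|_*:=\inf\big\{\|\nabla_\varepsilon f\|+\|v\|_E:\ u=f\varphi_*+v,\ f\text{ low and odd}\big\}.
$$
We have $\|f\varphi_*\|_E\lesssim\|f\|+\|\nabla_\varepsilon f\|$. Poincaré's inequality then gives $\|u\|_E\lesssim\varepsilon^{-2}\|u\|_*$.

For low $f$, $\mathcal H(f\varphi_*)=f\mathcal H\varphi_*$ up to negligible terms. Moreover $\varphi_*\mathcal H\varphi_*$ has zero mean in $\vartheta$. With (5.6) we obtain, for low $f,f'$ and up to negligible terms,
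$$
\begin{aligned}
Q(f\varphi_*,v)&=\iint\big(f_w\mathcal H\varphi_*-n_*Df\big)v-A^{-1}\varphi_*\,Df\,Dv,\\
Q(f\varphi_*,f'\varphi_*)&=-\iint A^{-1}\varphi_*^2\,Df\,Df' .
\end{aligned}\tag{6.3}
$$
The factor multiplying $v$ has the form $\varepsilon^{-1}(K_1,K_2)\cdot\nabla_\varepsilon f$, with $K_i$ two-scale. By (5.6) and parity, the means in $\vartheta$ satisfy
$$
\langle K_1\rangle=O(\varepsilon^2),\qquad\langle K_2\rangle=O(\varepsilon). \tag{6.4}
$$
The oscillating parts see only frequencies $\gtrsim\kappa$ of $v$, where $\|v\|\lesssim\varepsilon\|v\|_E$. Thus $Q$ is bounded in terms of $\|\nabla_\varepsilon f\|+\|v\|_E$.

Now differentiate (6.3) in $g$, transporting $f$ by $\mathcal X^\flat$ and $v$ by $\mathcal X$. The field $\mathcal X^\flat$ preserves two-scale functions and (6.4), and it acts on $\nabla_\varepsilon f$ by a slow matrix. The field $\varepsilon^2\beta_2\partial_w$ is bounded on low functions times two-scale functions. On the first term of (6.3) it gives $\iint\varepsilon v_w\beta_2K\cdot\nabla_\varepsilon f$, which is $O(\|v\|_E\|\nabla_\varepsilon f\|)$. Hence, for $u=f\varphi_*+v$,
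$$
\big|M(u)+2Q\big(u,\mathcal X(f\varphi_*)\big)-M(v)\big|\lesssim\|\nabla_\varepsilon f\|\big(\|\nabla_\varepsilon f\|+\|v\|_E\big), \tag{6.5}
$$
where $\|\mathcal X(f\varphi_*)\|_E\lesssim\varepsilon^{-2}\|\nabla_\varepsilon f\|$.

### 6.3 Passage to the limit

Suppose that (4.1) fails along a sequence $\varepsilon\to0$. Normalize $\|u\|_*=1$, and write $u=f\varphi_*+v$ with $\|\nabla_\varepsilon f\|+\|v\|_E\le2$. Then
$$
M(u)\le o(1),\qquad\|Lu\|_{E^*}=O(\varepsilon^8). \tag{6.6}
$$

We take all limits along a free ultrafilter. Let $\mathfrak h$ be the Hilbert space of bounded sequences in $L^2(\mathbb T^2)$, modulo those that tend to zero.

Put $\mathbf j=-i\varepsilon^2\partial$ and $\mathbf p=-i\varepsilon D_0$. Slow functions and the multipliers $m(\mathbf j,\mathbf p)$, $m\in C_0(\mathbb R^2)$, commute on $\mathfrak h$. The ranges of these multipliers span a closed subspace, the *finite part* of $\mathfrak h$. Conjugation by $e^{iS}$ maps $(\mathbf j,\mathbf p)$ to $(\mathbf j+1,\mathbf p+\nu)$. Hence $e^{iS}$ commutes with
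$$
j:=\mathbf j\bmod1,\qquad\lambda:=\mathbf p/\nu-\mathbf j .
$$
By the spectral theorem, a vector in the finite part is a square integrable field of Bloch functions of $\vartheta$, over a measure space on which $t,\alpha^\flat,j,\lambda$ are functions. Two-scale functions act on these fields by multiplication, and they preserve the complement of the finite part. We call $\{(j,\lambda)=(0,0)\}$ the *atom*.

The sequences $|\partial|^{1/2}v$, $Dv$ and $\nabla_\varepsilon f$ define vectors of $\mathfrak h$. Let $\hat v$ be the field of $v/\varepsilon$. Its modes $k\neq0$ are those of $|\partial|^{1/2}v$ divided by $|k|^{1/2}$. The identity $Dv=D_0v+\varepsilon\beta_1\partial v$ has three consequences.

- For $m\in C_c(\mathbb R\setminus0)$, the vector $m(\mathbf j)|\partial|^{1/2}v$ lies in the finite part.
- Off the atom, the field of $Dv$ is $\nu(\partial_s+i\lambda)\hat v$. This defines the mode $k=0$ when $j=0\ne\lambda$.
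- On the atom, the field of $Dv$ is $\nu(\partial_s\hat v+v_\tau)$, where $\nu v_\tau$ is the component of $D_0v$ at $\mathbf j=\mathbf p=0$.

Let $e$ be the field of $(\varepsilon\nu^{-1}D_0f-\varepsilon^2\partial f,\ \varepsilon^2\partial f)$, multiplied by the slow factor of $\varphi_*$. Off the atom $e=(i\lambda,ij)\hat f$ for a scalar field $\hat f$.

Test (6.6) with $\varepsilon e^{inS}m(\mathbf j,\mathbf p)y$, where $n\in\mathbb Z$, $m\in C_c^\infty$ and $y$ is any bounded sequence. The limit of (6.3) is given by $\ell_e$. By (3.4) and (3.5), almost everywhere,
$$
\hat u:=\hat v+\hat fe^{ij\vartheta}\varphi_0\in\ker q_{d,j,\lambda}\qquad\text{off the atom}, \tag{6.7}
$$
$$
q_{d,0,0}(\hat V,v')+\ell_e(v',\partial_sv')=0\quad\text{for all periodic }v'\qquad\text{on the atom}, \tag{6.8}
$$
where $\hat V:=\hat v-v_\tau\varphi_1$.

**Step 1: $v\to0$ in $L^2$.** Let $v_\infty$ be the limit of $v$. The sequence $\varepsilon^2\partial f$ tends weakly to zero, because it has zero mean, $D_0(\varepsilon^2\partial f)=\varepsilon\partial(\varepsilon D_0f)$, and $\rho$ is irrational.

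Test (6.6) with $\phi+\varepsilon\nu^{-1}(D_0\phi)\varphi_1(S)$, for a fixed smooth $\phi$. By Lemma 3.1(2) and (6.4), the contribution of $f\varphi_*$ pairs $\varepsilon^2\partial f$ with a fixed function, so it tends to zero. By (3.4) and (3.3), the contribution of $v$ tends to
$$
\langle|\partial_w|v_\infty,\phi\rangle-\iint\Omega^2\nu^{-2}D_0v_\infty\,D_0\phi\,d\theta .
$$
Since $\Omega^2/\nu^2=1/a_0$, the odd function $v_\infty$ is in the kernel of the operator $L$ of $\mathbf u_0$. By (N1), $v_\infty=0$.

**Step 2: $e=0$ on the atom.** Let $m_r=m(\mathbf j/r,\mathbf p/r)$, where $m\in C_c^\infty$ is even and equals $1$ near $0$. Test (6.6) with $(m_rf)\varphi_*$ and let $r\to0$. Using (6.8), we find that
$$
\mathfrak q(e)-q_{d,0,0}(\hat V)+v_\tau\,\overline{\ell_e(\varphi_1,1+\partial_s\varphi_1)}
$$
has zero integral over the atom.

By Lemma 3.1(2), the integral of the last term is the limit of $\iint K\,D_0v\;\varepsilon^2\partial m_rf$ for a slow function $K$. Two integrations by parts and Step 1 turn this into
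$$
\iint K\,\varepsilon\partial v\;\varepsilon D_0m_rf+o(1),
$$
which is $O(\sqrt r)$ in the limit. So the last term has zero integral, and Lemma 3.1(3) gives $e=0$.

By (6.8), $\hat V$ is then a multiple of $\varphi_0$. Thus it is the field of $f_0\varphi_*/\varepsilon$, for a bounded real odd sequence $f_0$ with $m_rf_0=f_0$ in $\mathfrak h$ for every $r$.

**Step 3: removing $f$.** Set
$$
f^r:=(1-m_r)f-m_rf_0,\qquad v^r:=v+f^r\varphi_* .
$$
Lemma 3.2 and (6.7) give $|\hat f|\lesssim\|\hat v\|$ for small $(j,\lambda)\ne0$. By dominated convergence, $f^r$ converges in $\mathfrak h$ as $r\to0$. By Step 2, $\nabla_\varepsilon(f-f^r)\to0$ in $\mathfrak h$.

Hence $Dv^r$ and $|\partial|^{1/2}v^r$ converge in $\mathfrak h$. Let $x$ be the limit of $Dv^r$. The limiting field of $v^r/\varepsilon$ is $\hat u$ off the atom and $v_\tau\varphi_1$ on it. By (6.5) and (6.6), in the limit $\varepsilon\to0$ followed by $r\to0$,
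$$
M(v^r)\le o(1),\qquad\|Lv^r\|_{E^*}=o(1).
$$

**Step 4: positivity.** We pass to the limit in (6.1) for $v^r$. The first term tends to zero.

Each harmonic $e^{inS}$ of the commutator term acts on $|\partial|^{1/2}v^r$ through a bounded symbol. This symbol is supported where $\mathbf j$ and $\mathbf j+n$ have opposite signs, and it vanishes at both ends. So this term sees only the finite part.

By (6.2), the limit of $M(v^r)$ is the sum of three contributions:

- off the atom, the integral of $\dot d\,\partial_\delta q(\hat u)$;
- on the atom, the integral of $\dot d\,(2d+O(d^2))|v_\tau|^2$, because $\varphi_1=O(d)$ and $\partial_\delta B=-2d+O(d^2)$;
- on the complement of the finite part, a positive definite form in $x$, because $\partial_\delta B<0$.

By Proposition 3.3 all three are nonnegative, and they vanish only if $x=0$. So $x=0$. Since $Q(v^r)\to0$, also $\|v^r\|_E\to0$. Then $u=(f-f^r)\varphi_*+v^r$ contradicts $\|u\|_*=1$. Proposition 4.2 is proved.

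## 7 Approximate inverse

In this section $\mathbf u$ is uniformly admissible, and its periodic part has $C^s$ norms at most $C_sN^s$. Exponents denoted by $C$ do not depend on Sobolev indices. Let $\Lambda=N^{C_1}$ with $C_1$ large, and
$$
\|f\|_s:=\|(1+|\nabla|/\Lambda)^sf\|_{L^2}.
$$
These norms are uniformly equivalent in conformal and Lagrangian coordinates.

For $0<\eta\le1$ put $L_\eta:=L+i\eta(\alpha_w+|\partial_w|)$. Let $\Pi_+$ and $\Pi_-$ project on the nonnegative and the negative frequencies in $w$. On the range of $\Pi_\pm$, the operator $\alpha_w^{-1}L_\eta$ coincides with the differential operator
$$
\mathsf P_\pm:=Da^{-1}D+z\,\partial_\alpha+i\eta,\qquad z=\mp i(1+i\eta).
$$

**Lemma 7.1 (Almost commuting operators).** *For $\mathsf P=\mathsf P_\pm$ and $m\ge1$ there are operators $\mathsf B,\mathsf B'$ of the form*
$$
\beta_m\partial_\alpha^m+\sum_{i<m}(\beta_i+\beta_i'D)\partial_\alpha^i,\qquad\|\beta_i\|_{C^k}+\|\beta_i'\|_{C^k}\lesssim_{m,k}N^{C(m-i+k)},
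$$
*with $\beta_m=1$ for $\mathsf B$, such that $\mathsf P\mathsf B-\mathsf B'\mathsf P$ is multiplication by a function of size $O(N^{Cm})$.*

*Proof.* Solve $1+D\mathsf q=\sqrt a/\mathfrak m$. The vector fields $X_1=(1+D\mathsf q)^{-1}D$ and $X_2=\partial_\alpha-\mathsf q_\alpha X_1$ are constant in the coordinates $\theta+\mathsf q\,(1,\rho)$. We have
$$
\mathsf P=\mathfrak m^{-2}X_1^2+zX_2+c_1X_1+c_0 .
$$
Replace $X_i$ by $X_i+X_i\phi$, where $2\mathfrak m^{-2}X_1\phi=c_1-\langle c_1\rangle$. The new operators still commute, and $c_1$ becomes constant.

We look for a formal series $\mathsf E=\sum_{i\ge0}\epsilon_iX_1^{-i}$ with $\epsilon_0=1$, and for constants $\mu_i$, such that
$$
\mathsf P\mathsf E=\mathsf E\Big(\mathfrak m^{-2}X_1^2+zX_2+c_1X_1+\sum_{i\ge0}\mu_iX_1^{-i}\Big).
$$
With $X_1,X_2$ acting on coefficients as vector fields, this means
$$
2\mathfrak m^{-2}X_1\epsilon_{i+1}=\sum_{l\le i}\epsilon_l\mu_{i-l}-\big(\mathfrak m^{-2}X_1^2+zX_2+c_1X_1+c_0\big)\epsilon_i .
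$$
The constant $\mu_i$ cancels the mean of the right side. Each step loses a fixed number of derivatives, so $\|\epsilon_i\|_{C^k}\lesssim N^{C(i+k)}$.

The series $\mathsf EX_1^{2m}\mathsf E^{-1}$ commutes with $\mathsf P$. Let $\mathsf B_0$ be its differential part. Then $[\mathsf P,\mathsf B_0]$ is a differential operator in $X_1$. It is also minus the commutator of $\mathsf P$ with a series of order $-1$, so it has order zero.

Divide $\mathsf B_0=\mathsf B+\mathsf B_1\mathsf P$, with $\mathsf B$ of degree at most one in $D$, and put $\mathsf B'=\mathsf B_0-\mathsf P\mathsf B_1$. Then $\mathsf P\mathsf B-\mathsf B'\mathsf P=[\mathsf P,\mathsf B_0]$, which forces $\mathsf B'$ to have degree at most one in $D$. Giving $D$ weight one and $\partial_\alpha$ weight two yields the stated form. The leading coefficient of $\mathsf B$ is the constant $(-z\mathfrak m^2)^m$, which we normalize. ∎

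**Proposition 7.2 (Regularized inverse).** *The operator $L_\eta$ is invertible on $C^\infty$, and for all $s\ge0$*
$$
\|L_\eta^{-1}f\|_s\lesssim_s(\Lambda/\eta)^C\|f\|_s. \tag{7.1}
$$

*Proof.* The imaginary and real parts of $\langle L_\eta u,u\rangle$ show that $L_\eta$ is coercive on $E$, with constant $\gtrsim\eta$. The Lax–Milgram lemma and difference quotients in $\theta$ give a smooth solution $u$ of $L_\eta u=f$. They also give (7.1) for $s\le3$.

Let $m>3$, $u_\pm=\Pi_\pm u$ and $R:=\|f\|_m+\|u\|_{m-1}$. Solving the equation for $D^2u$ gives
$$
\Lambda^{-m}\|\nabla^{m-2}D^2u\|_0\lesssim N^C\Lambda^{-1}R .
$$
By integration by parts,
$$
\Lambda^{-m}\|D\partial_\alpha^{m-1}u\|_0\lesssim\big(N^C\Lambda^{-1}R\,\|u\|_m\big)^{1/2}.
$$

Commutators of $\Pi_\pm$ with the coefficients are smoothing in $w$. The operators $\mathsf B_\pm,\mathsf B'_\pm$ contain at most one time derivative. Lemma 7.1 therefore gives
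$$
\|L_\eta\mathsf B_\pm u_\pm\|_0\lesssim N^C\Lambda^m\|f\|_m+N^{Cm}\|u\|_{H^3}.
$$
By coercivity, $\Lambda^{-m}\|\mathsf B_\pm u_\pm\|_0\lesssim(\Lambda/\eta)^C\|f\|_m$. By the form of $\mathsf B_\pm$, this bound and the two before it imply
$$
\|u\|_m\lesssim(\Lambda/\eta)^C\|f\|_m+R+(R\|u\|_m)^{1/2}.
$$
The term $\|u\|_{m-1}$ is absorbed by interpolation. ∎

**Lemma 7.3 (Measure estimate).** *Let $\mathbf u(g)$ be a uniformly admissible $C^1$ family on an interval of length at most $1$. Suppose that $\mathbf u$ and $\partial_g\mathbf u$ are bounded by $K$ in $C^{10}$, and that for real odd $u$*
$$
\|u\|_{L^2}^2\le\pm K\langle(\partial_g\mathcal L)u,u\rangle+K^{10}\|\mathcal Lu\|_{L^2}^2 . \tag{7.2}
$$
*Then, for large $J\ge K$ and all $g$ outside a set of measure $J^{-1}$,*
$$
\|u\|_{L^2}\le J^C\|\mathcal Lu\|_{L^2}\quad\text{for all odd trigonometric polynomials }u(\theta)\text{ of degree}\le J. \tag{7.3}
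$$

*Proof.* Take the sign $+$, and let $\Pi$ project on these polynomials. On an interval $[g_1,g_1+J^{-C'}]$ consider the symmetric matrix
$$
H(g):=\Pi\mathcal L\Pi+K^9(g-g_1)\,\Pi\mathcal L^2\Pi .
$$
If $C'$ is large, (7.2) gives $H'\ge1/(2K)$. So each of the $O(J^2)$ eigenvalues of $H$ increases at least at that rate.

If $\|\mathcal Lu\|\le J^{-C}\|u\|$ for some such $u\neq0$, then $H$ has an eigenvalue of size at most $J^{C'-C}$. Sum the measures over the eigenvalues and over the intervals, and take $C$ large. ∎

**Proposition 7.4 (Inversion).**

1. *If a fixed admissible $\mathbf u$ satisfies (7.3) for all large dyadic $J$, then (N1) holds.*

2. *Let $\mathbf w=(\mathbf u,\mathbf v)$ and $G(\mathbf w):=(F(\mathbf u),\ dF(\mathbf u)\mathbf v-e_3)$. Assume that the periodic part of $\mathbf w$ has degree at most $N$, and that $|\mathbf v|\le N$. Let $N_+=\Lambda^2$, and assume (7.3) for $J=N_+^4$. Let $\eta$ be any fixed negative power of $N$. Then there is a linear map $\mathcal A$ such that, for $f$ of degree at most $N_+$,*
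$$
\|\mathcal Af\|_{s+2}\lesssim_sN_+^{C_2}\|f\|_s,\qquad\|dG(\mathbf w)\mathcal Af-f\|_s\lesssim_sN_+^{C_2}\big(\eta+\|G(\mathbf w)\|_0\big)\|f\|_s. \tag{7.4}
$$
*The exponent $C_2$ depends neither on $s$ nor on the power defining $\eta$.*

*Proof.* By truncation, (7.3) gives for all smooth odd $u$ and all $k\ge2$
$$
\|u\|_0\lesssim_kJ^C\|Lu\|_0+J^C(\Lambda/J)^k\|u\|_k. \tag{7.5}
$$
The same bound holds with $L_\eta$ in place of $L$, by (7.1) if $\eta\ge J^{-C}$ and by perturbation otherwise.

*Item 1.* Let $u_\eta=L_\eta^{-1}f$, and take $J$ to be a small fixed power of $1/\eta$. By (7.1), the last term of (7.5) is $O(\eta)$ for large $k$. Interpolating with (7.1), we get $\|u_\eta\|_s\lesssim_s\eta^{-1/4}$ for all $s$.

Thus $L(u_\eta-u_{\eta/2})=O(\eta^{3/4})$, and the same argument gives $\|u_\eta-u_{\eta/2}\|_s\lesssim_s\eta^{1/4}$. The dyadic sequence $u_\eta$ converges in $C^\infty$ to a solution of $Lu=f$.

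*Item 2.* Let $\mathcal T$ be truncation at degree $N_+^2$ followed by $\operatorname{Re}L_\eta^{-1}$. By (7.5) and (7.1), the norm of $\mathcal T$ is $O(J^C)$ for $s=0$. Interpolation with (7.1) at a very large index makes it $O(J^{C+1})$ for every $s$.

Apply Lemma 2.1 with $\varphi=\mathcal Th$, and subtract $\varrho\mathbf v$. The error $L\varphi-h$ consists of a term with a factor $\eta$ and of the tail of $h$ beyond degree $N_+^2$. This tail is smaller than any power of $N_+^{-1}$, since $\|h\|_k\lesssim_kN_+^{k+C}\|f\|_0$ for all $k$.

This inverts $dF$ with the bounds (7.4). The operator $dG$ is triangular with $dF$ on its diagonal, so we apply the construction twice. ∎

## 8 Proof of Theorem 4.3

In Lagrangian coordinates, a change of $\mathbf u$ affects only $a$ and the smooth kernel of $\mathcal N-|\partial_\alpha|$. After an integration by parts in (2.6), it changes $Q$ and $M$ by bounded forms on $E$. Hence (4.1), with a factor $2$, holds for every family within a sufficiently high power of $\varepsilon$ of $\mathbf u^\varepsilon$ in $C^1(I;C^{10})$. For all such families it implies (7.2), with $K$ a fixed power of $1/\varepsilon$.

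Let $N_0$ be a large power of $1/\varepsilon$, and $N_{n+1}=N_n^{2C_1}$. Fix $\mathsf a$ so large that $N_{n+1}^{2C_2+20}\le N_n^{\mathsf a/10}$.

We construct families $\mathbf w_n\in C^1(I)$ of degree at most $N_n$, and decreasing sets $\mathcal G_n\subset I$ that are finite unions of intervals, such that
$$
\|G(\mathbf w_n)\|_{L^2}+\|\partial_g[G(\mathbf w_n)]\|_{L^2}\le N_n^{-\mathsf a}\ \text{ on }\mathcal G_n,\qquad\|\mathbf w_{n+1}-\mathbf w_n\|_{C^1(I;C^{10})}\le N_n^{-\mathsf a/2}. \tag{8.1}
$$
We take $\mathcal G_0=I$, and $\mathbf w_0$ is the truncation of $(\mathbf u^\varepsilon,\mathbf v^\varepsilon)$.

**The iterative step.** Write $N=N_n$, $N_+=N_{n+1}$, and let $\Pi$ be truncation at degree $N_+$. Divide $I$ into intervals of length about $N^{-\mathsf a/3}$. Keep those that lie in $\mathcal G_n$ and contain a point at which (7.3) holds for $J=N_+^4$.

On a retained interval, let $\mathcal A$ be the operator of Proposition 7.4 at that point, with $\eta=N^{-\mathsf a}$. Let $\mathcal Q$ be the quadratic part of $G$. The equation $\Pi G(\mathbf w_n+\mathcal Af)=0$ reads
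$$
f=-\Pi G(\mathbf w_n)+\Pi\big(f-dG(\mathbf w_n)\mathcal Af\big)-\Pi\mathcal Q(\mathcal Af).
$$
By (7.4), the linear term has norm $O(N_+^{C_2+2}N^{-\mathsf a/3})$ throughout the interval. So for each fixed $s\ge2$ and large $N$, the right side is a contraction on a ball $\|f\|_s\lesssim N^{-\mathsf a}$. Its fixed point is $C^1$ in $g$, with $\|\partial_gf\|_s\lesssim N_+^{C_2+2}N^{-\mathsf a}$.

The residual of $\mathbf w_n+\Pi\mathcal Af$ comes only from tails beyond degree $N_+$. Together with its $g$-derivative, it is
$$
O\big(N_+^C(\Lambda/N_+)^s\big)=O\big(N_+^{C-s/2}\big). \tag{8.2}
$$
For $s=s(\mathsf a)$ this is at most $N_+^{-\mathsf a}$.

Multiply each correction $\Pi\mathcal Af$ by a cutoff in $g$ that is supported in its interval and equals $1$ outside a fraction $1/N$ of it. This defines $\mathbf w_{n+1}$, and $\mathcal G_{n+1}$ is the set where a cutoff equals $1$. The cutoff costs a factor $N^{1+\mathsf a/3}$ in $C^1(I)$, so (8.1) holds.

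The set $\mathcal G_n$ has at most $N_{n-1}^{\mathsf a/3}$ components. With Lemma 7.3 this gives $|\mathcal G_n\setminus\mathcal G_{n+1}|\lesssim1/N_n$.

**The limit.** As $n\to\infty$, (8.2) applies with arbitrarily large $s$. So the residuals, and hence the corrections, decay faster than any power of $N_n$. Thus $\mathbf w_n$ converges in $C^1(I;C^\infty)$ to a family $(\mathbf u,\mathbf v)$, which solves $G=0$ on $\bigcap_n\mathcal G_n$.

At the non-isolated points of this set we may differentiate in $g$, which gives (N2). Finally apply Lemma 7.3 to the limit family, for all large dyadic $J$. The Borel–Cantelli lemma and Proposition 7.4(1) give (N1) for almost every $g$. ∎

## Appendix A. Non-degeneracy of Stokes waves

We prove item 1 of Theorem 1.2. The waves of the global branch are graphs [BT], and $A>0$ by [Wu]. They depend analytically on the local parameters in every $C^s$, by elliptic regularity.

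On the time frequency $n$, the operator $L$ is given by the form $q$ with $(j,\lambda)=(0,n/\rho)$. This is an elliptic operator on the circle. Each of the following conditions holds for all sufficiently small nonzero waves.

- *$\Omega$ has nonzero derivative along the branch.* This follows from (3.1).
- *$\mathfrak m=\rho\langle\sqrt{a_\delta}\rangle_s/\Omega$ has nonzero derivative.* This also follows from (3.1).
- *The operator for $n=0$ is invertible on odd functions.* This is Lemma 3.1.
- *The operator for a given $n\neq0$ is invertible.* At rest its symbol $|k|-(k+n/\rho)^2$ does not vanish, because $\rho$ is neither rational nor quadratic.

By analyticity and the analytic Fredholm theorem, each condition fails only on a discrete subset of the branch. We may therefore work on a short compact arc parametrized by $g=\rho^2/\Omega^2$, on which $\partial_g\mathfrak m\ne0$.

Differentiating along the arc gives $\mathbf u_g$. Combining this with the scaling of time gives $\mathbf u_\rho$. So (N2) and (N3) hold.

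For (N1), solve $D\sigma=\sqrt a/\mathfrak m$ with $\sigma-t$ periodic and odd. Take $\chi=-\partial_g\sigma/D\sigma$, which does not depend on $t$. Then $\mathcal X(D\sigma)=-(D\chi)D\sigma$, and therefore
$$
2a^{-1}D\chi-\mathcal Xa^{-1}=2a^{-1}\,\partial_g\mathfrak m/\mathfrak m .
$$
Formula (2.7) gives
$$
M(u)=Q\big(u,(D\chi)u\big)+\frac{2\partial_g\mathfrak m}{\mathfrak m}\iint a^{-1}(Du)^2d\theta+O\big(\|u\|_{L^2}\|u\|_E\big).
$$
On the invariant subspace of time frequencies $|n|\ge n_0$, we have $\|u\|_{L^2}\lesssim n_0^{-1/2}\|u\|_E$. For large $n_0$ we also have $\|u\|_E^2\lesssim\|Du\|^2+|Q(u)|$ there. Hence (7.2) holds on this subspace.

The proofs of Lemma 7.3 and Proposition 7.4(1) apply to this subspace, and show that $L$ is onto there for almost every $g$. The finitely many remaining frequencies are invertible outside a discrete set. ∎

## References

[AIT] A. Ai, M. Ifrim, D. Tataru, *Two dimensional gravity waves at low regularity I: Energy estimates*, arXiv:1910.05323.

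[BBHM] P. Baldi, M. Berti, E. Haus, R. Montalto, *Time quasi-periodic gravity water waves in finite depth*, Invent. Math. 214 (2018).

[B] M. Berti, *Long time dynamics of space periodic water waves*, arXiv:2512.22115.

[BB] M. Berti, P. Bolle, *Quasi-periodic solutions with Sobolev regularity of NLS on $\mathbb T^d$ with a multiplicative potential*, J. Eur. Math. Soc. 15 (2013).

[BBP] M. Berti, P. Bolle, M. Procesi, *An abstract Nash–Moser theorem with parameters and applications to PDEs*, Ann. Inst. H. Poincaré C 27 (2010).

[BFM1] M. Berti, L. Franzoi, A. Maspero, *Traveling quasi-periodic water waves with constant vorticity*, Arch. Ration. Mech. Anal. 240 (2021).

[BFM2] M. Berti, L. Franzoi, A. Maspero, *Pure gravity traveling quasi-periodic water waves with constant vorticity*, arXiv:2101.12006.

[BMV] M. Berti, A. Maspero, P. Ventura, *Full description of Benjamin–Feir instability of Stokes waves in deep water*, Invent. Math. 230 (2022).

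[BT] B. Buffoni, J. Toland, *Analytic Theory of Global Bifurcation*, Princeton University Press, 2003.

[FG] R. Feola, F. Giuliani, *Quasi-periodic traveling waves on an infinitely deep perfect fluid under gravity*, Mem. Amer. Math. Soc. 295 (2024).

[FMT] R. Feola, R. Montalto, S. Terracina, *Time quasi-periodic three-dimensional traveling gravity water waves*, arXiv:2509.10318.

[G] P. Gérard, *Mesures semi-classiques et ondes de Bloch*, Séminaire EDP, École Polytechnique, 1990–91.

[H+] F. Henyey, D. Creamer, K. Dysthe, R. Schult, J. Wright, *The energy and action of small waves riding on large waves*, J. Fluid Mech. 189 (1988).

[IPT] G. Iooss, P. Plotnikov, J. Toland, *Standing waves on an infinitely deep perfect fluid under gravity*, Arch. Ration. Mech. Anal. 177 (2005).

[Le] H. Lewy, *A note on harmonic functions and a hydrodynamical application*, Proc. Amer. Math. Soc. 3 (1952).

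[LH] M. Longuet-Higgins, *The propagation of short surface waves on longer gravity waves*, J. Fluid Mech. 177 (1987).

[LHS] M. Longuet-Higgins, R. Stewart, *Changes in the form of short gravity waves on long waves and tidal currents*, J. Fluid Mech. 8 (1960).

[Lu] J. Luke, *A perturbation method for nonlinear dispersive wave problems*, Proc. Roy. Soc. A 292 (1966).

[Mo] E. Mourre, *Absence of singular continuous spectrum for certain self-adjoint operators*, Comm. Math. Phys. 78 (1981).

[NS] H. Nguyen, W. Strauss, *Proof of modulational instability of Stokes waves in deep water*, Comm. Pure Appl. Math. 76 (2023).

[PT] P. Plotnikov, J. Toland, *Nash–Moser theory for standing water waves*, Arch. Ration. Mech. Anal. 159 (2001).

[Wh] G. Whitham, *Linear and Nonlinear Waves*, Wiley, 1974.

[Wu] S. Wu, *Well-posedness in Sobolev spaces of the full water wave problem in 2-D*, Invent. Math. 130 (1997).

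[ZS] V. Zakharov, A. Shabat, *A scheme for integrating the nonlinear equations of mathematical physics by the method of the inverse scattering problem I*, Funct. Anal. Appl. 8 (1974).
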